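\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Ab}{\mathbf A}
\newcommand{\Db}{\mathbf D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Bulk superconductivity in three dimensions]{The onset of bulk superconductivity in three dimensions}
\author{Claude}
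\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of the three-dimensional Ginzburg--Landau functional when the parameter $\kappa$ is large and the applied field $H$ is close to the second critical field. We prove that bulk superconductivity appears in the window $|H-\kappa|=O(\kappa^{-1})$, far inside the window $O(\sqrt\kappa)$ detected by the ground state energy. Below this window Abrikosov's formula for the density holds, and above it the order parameter decays exponentially along the field lines. Inside it there is no threshold: in every smooth sample the superconducting surface feeds the bulk along an open set of field lines, with a density obeying an inverse square law. The proofs rest on an optimal pointwise bound and a monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be a bounded, simply connected domain with smooth boundary. A superconductor occupying $\Omega$ in the uniform applied field $He_3$ is described by the functional
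\begin{equation}\label{GL}
\mathcal E(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\kappa H\Ab)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4\Big)dx+(\kappa H)^2\int_{\R^3}|\curl\Ab-e_3|^2dx ,
\end{equation}
where $\psi\in H^1(\Omega;\C)$ is the order parameter and $\Ab\in H^1_{\rm loc}(\R^3;\R^3)$ is the magnetic potential.

For large $\kappa$, vortices enter the sample at a field $H_{C_1}$, superconductivity retreats to the boundary at $H_{C_2}\approx\kappa$, and it disappears at $H_{C_3}$. The second transition is the hardest to locate, because the boundary is superconducting on both sides of it. Abrikosov's theory of an infinite sample \cite{Ab} predicts that
\begin{equation}\label{law}
\text{local mean of }|\psi|^2\ \approx\ 2E_2\,[1-H/\kappa]_+ ,
\end{equation}
with a universal constant $E_2$. We ask how close to $H=\kappa$ this law survives in a bounded sample, and what replaces it afterwards.

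\subsection{Earlier results}
In two dimensions, the bulk energy near $H_{C_2}$ was analysed by Sandier and Serfaty \cite{SS} and by Aftalion and Serfaty \cite{AS}. Their work defines $E_2\in(0,\frac12]$; see Section~\ref{sec:bulk}. The recent preprints \cite{DS,LLL} identify $1/(2E_2)$ with the Abrikosov ratio of the triangular lattice, approximately $1.1596$. We do not use this value.

Fournais and Kachmar \cite{FK} showed that in two dimensions the bulk energy overtakes the surface energy when $\kappa-H$ is of order $\sqrt\kappa$. Their main tool, which refines \cite{FH}, is the bound
\begin{equation}\label{FKbound}
|\psi|\le C\max\big(|\kappa/H-1|^{1/2},\kappa^{-1+\delta}\big)\quad\text{at distance at least $\kappa^{-1+\delta}$ from the boundary.}
\end{equation}
The energy asymptotics were extended to three dimensions in \cite{FK3} and, with Persson, in \cite{FKP}. When $H/\kappa\to1$, the minimum of \eqref{GL} is to leading order the sum of a surface term of order $\kappa$ and the bulk term $-E_2|\Omega|[\kappa-H]_+^2$. In the regime where the bulk term dominates, \eqref{law} was proved by Kachmar \cite{Ka} in two dimensions and by Kachmar and Nasrallah \cite{KN} in three. For fields sufficiently far above $\kappa$, decay away from the boundary of a three-dimensional sample was proved by Almog \cite{Al} and Pan \cite{Pa}.

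The scale $\sqrt\kappa$ tells when the bulk becomes visible in the total energy. It does not tell when the bulk becomes superconducting. At the scale found below, the energy at stake in the bulk is of order $\kappa^{-2}$, against a surface energy of order $\kappa$.

\subsection{Main results}
We let $\kappa\to\infty$ along any sequence and write
\begin{equation}\label{regime}
H=\kappa-\frac{\lambda}{\kappa},\qquad \lambda=\lambda(\kappa)=o(\kappa^2),\qquad \mu=\max(1,|\lambda|^{1/2}).
\end{equation}
This covers all fields with $H/\kappa\to1$. Points of $\R^3$ are written $x=(x',x_3)$.

A \emph{chord} is a connected component of the intersection of $\Omega$ with a line parallel to $e_3$. Let $\ell(x)$ be the distance from $x\in\Omega$ to the nearer end of its chord. For $\lambda_0\in\R$, let $F_{\lambda_0}$ be the function on $\Omega$ whose restriction to each chord is the unique positive solution of
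\begin{equation}\label{large}
F''=F^3-\lambda_0F,\qquad F\to+\infty\ \text{ at both ends}
\end{equation}
(see Section~\ref{sec:window}).

\begin{thm}\label{thm:main}
Assume \eqref{regime} and let $(\psi,\Ab)$ be minimizers of \eqref{GL}.
\begin{enumerate}
\item If $\lambda\to+\infty$, then for every nonempty open set $U\Subset\Omega$,
\[
\frac1{|U|}\int_U|\psi|^2=(2E_2+o(1))\Big(1-\frac H\kappa\Big),\qquad
\frac1{|U|}\int_U|\psi|^4=(2E_2+o(1))\Big(1-\frac H\kappa\Big)^2 .
\]
\item If $\lambda\to\lambda_0\in\R$, then $\kappa^2|\psi|^2$ is bounded in $L^\infty_{\rm loc}(\Omega)$, and each of its weak-$*$ limit points $\rho$ satisfies $\rho\le2E_2F_{\lambda_0}^2$ almost everywhere.
\item If $\lambda\to-\infty$, then for every $U\Subset\Omega$ and every $0<s<\min_{\overline U}\ell$ there is $C$ such that, for large $\kappa$,
\[
\kappa\|\psi\|_{L^\infty(U)}\le Ce^{-s\sqrt{|\lambda|}} .
\]
\end{enumerate}
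\end{thm}

Thus \eqref{law} holds as soon as $\kappa-H\gg\kappa^{-1}$. One might expect the bulk density to vanish at some finite value of $\lambda_0$, which would define $H_{C_2}$. The next theorem shows that this happens in no smooth sample.

For $p\in\partial\Omega$, let $\tau(p)\in[0,\infty]$ be the tangent of the angle between the normal line at $p$ and the direction $e_3$. The normal points in opposite directions at the lowest and highest points of $\partial\Omega$. Hence $\tau$ takes every positive value, by continuity.

\begin{thm}\label{thm:lower}
There is $\tau_*=\tau_*(\Omega)>0$ with the following property. Let the chord through $x\in\Omega$ have an end $p$ with $0<\tau(p)<\tau_*$, and let $U\Subset\Omega$ be a neighborhood of $x$. Assume \eqref{regime} with $\lambda$ bounded above. Then there is $c>0$ such that, for large $\kappa$, every minimizer satisfies
\[
\kappa^2\int_U|\psi|^2\ge c\,\exp\big(-2|x-p|\sqrt{[-\lambda]_+}\,\big).
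\]
\end{thm}

The points $x$ covered by this theorem form a nonempty open set $\Omega_*$. When $p$ is the nearer end of the chord, the exponential rate matches that of Theorem~\ref{thm:main}(3).

\begin{corol}\label{cor}
Assume \eqref{regime} and let $U\Subset\Omega$ be an open set meeting $\Omega_*$. For minimizers, $\kappa^2\int_U|\psi|^2$ tends to $\infty$ if and only if $\kappa(\kappa-H)\to+\infty$, and tends to $0$ if and only if $\kappa(\kappa-H)\to-\infty$. If $\kappa(\kappa-H)$ is bounded, it stays between two positive constants for large $\kappa$.
\end{corol}

In this sense the second critical field of a three-dimensional sample is a crossover, of width exactly $\kappa^{-1}$. The cause is a long tail of the surface state along the field lines, which has no counterpart in two dimensions. Near a point $p$ with $\tau(p)<\infty$, the domain has the form $\{\pm(x_3-\varphi(x'))>0\}$, with $|\nabla\varphi(p')|=\tau(p)$.

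\begin{thm}\label{thm:tail}
For every $\eta>0$ there is $\tau_0=\tau_0(\eta,\Omega)>0$ with the following property. Assume \eqref{regime}, let $0<\tau(p)<\tau_0$, and let $r>0$ be small enough. Then there is $N$ such that, for large $\kappa$, every minimizer satisfies
\[
\Big|\frac{\kappa^2t^2}{\pi r^2}\int_{|x'-p'|<r}|\psi(x',\varphi(x')\pm t)|^2dx'-4E_2\Big|\le\eta\qquad\text{for }\ \frac N\kappa\le t\le\frac1{N\mu}.
\]
\end{thm}

For bounded $\lambda$ this inverse square law reaches macroscopic distances. So \eqref{law} fails for every bounded $\lambda$, and the hypothesis of Theorem~\ref{thm:main}(1) is optimal. Since $F_{\lambda_0}^2\sim2/t^2$ at distance $t$ from an end of a chord, the constant $2E_2$ in Theorem~\ref{thm:main}(2) is optimal too.

All these results depend on the following three-dimensional counterpart of \eqref{FKbound}. By Theorems~\ref{thm:main}(1) and~\ref{thm:tail}, neither of its two terms can be improved.

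\begin{thm}\label{thm:Linfty}
There are $C$ and $\kappa_0$, depending only on $\Omega$, such that for $\kappa\ge\kappa_0$ and $|\kappa/H-1|\le\frac14$ every critical point of \eqref{GL} satisfies
\[
|\psi(x)|\le C\Big(\Big[1-\frac H\kappa\Big]_+^{1/2}+\frac1{\kappa\dist(x,\partial\Omega)}\Big),\qquad x\in\Omega .
\]
\end{thm}

\begin{rem}
We do not prove that $\Omega_*$ can be replaced by the union of all chords that meet the boundary obliquely. Nor do we compute $\rho$ along a whole chord. We expect it to depend on the relative position of the vortex patterns at the two ends.
\end{rem}

Several ideas below are borrowed. The use of the lowest Landau level for $L^\infty$-bounds comes from \cite{FH,FK}; we replace their blow-up argument by a weighted estimate in a tube around a field line. The bounds along the tube are of Keller--Osserman type \cite{Ke,Os}. The monotone quantity of Section~\ref{sec:mono} adapts the classical Emden--Fowler energy, and we use weights of Agmon and Carleman type. That an oblique boundary lowers the linear ground state energy is due to Lu and Pan \cite{LP}. An order parameter decaying like $1/t$ from an ordered surface is familiar from the mean-field theory of semi-infinite systems \cite{LR}.

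Section~\ref{sec:prel} contains a priori estimates and the two limiting problems. Theorem~\ref{thm:Linfty} is proved in Section~\ref{sec:Linfty}. Section~\ref{sec:upper} gives parts (2) and (3) of Theorem~\ref{thm:main}, and Section~\ref{sec:lower} gives Theorems~\ref{thm:tail} and~\ref{thm:lower}. Section~\ref{sec:final} treats the Abrikosov regime and the corollary.

\section{Preliminaries}\label{sec:prel}

\subsection{A priori estimates}
Throughout, $(\psi,\Ab)$ is a critical point, $|\kappa/H-1|\le\frac14$, and $\kappa$ is large. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $\Omega$. We put
\[
\ep=(\kappa H)^{-1/2},\quad\lambda=\kappa(\kappa-H),\quad u=\kappa\psi,\quad h=\kappa H(\curl\Ab-e_3),\quad d=\dist(\cdot,\partial\Omega).
\]
Thus $\ep$ is comparable to $\kappa^{-1}$ and $\ep^2|\lambda|\le\frac14$. Let $\Db=(D_1,D_2,D_3)=\nabla-i\kappa H\Ab$. The Ginzburg--Landau equations are
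\begin{equation}\label{eqs}
\begin{aligned}
&-\Db^2u=(\kappa^2-|u|^2)u\ \text{ in }\Omega,\qquad\nu\cdot\Db u=0\ \text{ on }\partial\Omega,\\
&\curl h=j:=\kappa^{-2}\im(\bar u\,\Db u)\mathbf 1_\Omega,\qquad\Div h=0\ \text{ in }\R^3,
\end{aligned}
\end{equation}
where $\nu$ is the unit normal. It is standard that $|\psi|\le1$ and that solutions are smooth in $\Omega$ in the Coulomb gauge \cite{FHb}. Since $h\in L^2(\R^3)$, it is the Biot--Savart field of $j$, so
\begin{equation}\label{BS}
|h(x)|\le C\int_\Omega|x-y|^{-2}|j(y)|\,dy .
\end{equation}

Set $D_\pm=D_1\pm iD_2$, $\partial_\pm=\partial_1\pm i\partial_2$ and $h_+=h_1+ih_2$. Then
\begin{equation}\label{comm}
\begin{gathered}
D_\mp D_\pm=D_1^2+D_2^2\pm(\ep^{-2}+h_3),\qquad[D_+,D_3]=h_+,\\
\partial_\pm(\bar v_1v_2)=\overline{D_\mp v_1}\,v_2+\bar v_1D_\pm v_2 .
\end{gathered}
\end{equation}
The function $w=D_+u$ measures the distance from $u$ to the lowest Landau level. The first equation in \eqref{eqs} becomes
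\begin{equation}\label{equ}
-D_-w-D_3^2u=(\lambda-h_3-|u|^2)u .
\end{equation}

We fix $\sigma=\frac1{10}$ and introduce two local sizes,
\[
\cM(x)^2=\ep^{-3}\int_\Omega e^{-\sigma|x-y|/\ep}|u(y)|^2dy,\qquad
\fh(x)=1+\sup_{y\in\Omega}e^{-\sigma|x-y|/\ep}|h(y)| .
\]
Between $x$ and $y$, both $\cM^2$ and $\fh$ change by a factor at most $e^{\sigma|x-y|/\ep}$. Let $\Ab_0(y)=\frac12(-y_2,y_1,0)$.

\begin{lem}\label{lem:apriori}
For each $x\in\overline\Omega$ there is a gauge in which $y\mapsto\ep^{-1}\Ab(x+\ep y)$ is divergence free and equals $\Ab_0+O_R(\ep^{1/2})$ in $W^{1,6}(B(0,R))$, for every $R$. In this gauge the $C^{1,1/2}$ norm of $y\mapsto u(x+\ep y)$, on the part of its domain where $|y|<2$, is at most
\[
C\Big(\ep^{-3}\int_{\Omega\cap B(x,4\ep)}|u|^2\Big)^{1/2}.
\]
In particular,
\begin{equation}\label{apriori}
|u|+\ep|\Db u|\le C\cM\le C\ep^{-1},\qquad|j|\le C\ep\cM^2,\qquad|h|\le C\ep^{-1}.
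\end{equation}
\end{lem}

\begin{proof}
Testing \eqref{eqs} with $\bar u$ gives $\|\Db u\|_2\le\kappa\|u\|_2$. Hence $\|h\|_6\le C\|\nabla h\|_2=C\|j\|_2\le C\kappa$. In the Coulomb gauge, $\kappa H\Ab=\ep^{-2}\Ab_0+a$ with $\|\nabla a\|_6\le C\kappa$. Subtracting the constant $\Ab(x)$ and rescaling gives the first assertion.

The rescaled function solves a linear elliptic equation with principal part $\Delta$ and bounded coefficients. Its normal derivative is the product of the function with a coefficient bounded in $W^{1,6}$. The local $H^1$, $W^{2,2}$ and $W^{2,6}$ estimates for the Neumann problem, applied in turn, give the second assertion. Now \eqref{apriori} follows from $|u|\le\kappa$ and \eqref{BS}.
\end{proof}

If $(\psi,\Ab)$ is a minimizer, then $u$ minimizes
\[
\cF(v)=\int_\Omega\Big(|\Db v|^2-\kappa^2|v|^2+\frac12|v|^4\Big).
\]
For a real Lipschitz function $\zeta$, testing \eqref{eqs} with $\zeta^2\bar u$ and with $\bar u$ gives
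\begin{equation}\label{IMS}
\cF(\zeta u)-\cF(u)=\int_\Omega|\nabla\zeta|^2|u|^2+\frac12\int_\Omega(1-\zeta^2)^2|u|^4 .
\end{equation}
Comparing a minimizer $u$ with $\zeta u+v$, we obtain
\begin{equation}\label{compare}
-\cF(v)\le\int_\Omega|\nabla\zeta|^2|u|^2+\frac12\int_\Omega(1-\zeta^2)^2|u|^4\qquad\text{if }\operatorname{supp}v\subset\{\zeta=0\}.
\end{equation}

\subsection{The limiting bulk problem}\label{sec:bulk}
Let $\Db^0=\nabla-i\Ab_0$, in two or three variables, and let $S_R=(-R/2,R/2)^2$. We use the following results of \cite{SS,AS}, as stated in \cite[Section~2.3]{FK}.

\begin{thm}\label{thm:AS}
For $0<b<1$ the limit
\[
g(b)=\lim_{R\to\infty}R^{-2}\inf_{v\in H^1_0(S_R)}\int_{S_R}\Big(b|\Db^0v|^2-|v|^2+\frac12|v|^4\Big)
\]
exists, and $g(b)/(1-b)^2\to-E_2$ as $b\to1$, where $0<E_2\le\frac12$. For $R^2\in2\pi\mathbb N$, consider the solutions of $D^0_+\phi=0$ that are magnetically periodic with cell $S_R$. The minimum of $R^{-2}\int_{S_R}(\frac12|\phi|^4-|\phi|^2)$ over these solutions tends to $-E_2$ as $R\to\infty$.
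\end{thm}

From now on $\beta=1/(2E_2)$.

\begin{lem}\label{lem:beta}
Let $\eta>0$ and $C_0>0$.
\begin{enumerate}
\item There is a magnetically periodic solution of $D_+^0\phi=0$ for which $|\phi|^2$ has mean $1$ and $|\phi|^4$ has mean at most $\beta+\eta$.
\item There is $R$ such that, if $D^0_+\phi=0$ and $|\phi|\le C_0$ in $S_R$, then the means $\rho$ of $|\phi|^2$ and $q$ of $|\phi|^4$ over $S_R$ satisfy $q\ge\beta\rho^2-\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:AS} by optimizing over multiples of $\phi$. For (2) we may assume $\beta\rho^2\ge\eta$. Let $\zeta=\min(1,\dist(\cdot,\partial S_R))$ and $v=((1-b)/\beta\rho)^{1/2}\zeta\phi$. Since $\int|\Db^0v|^2=\int|v|^2+\int|D_+^0v|^2$, the definition of $g$ gives
\[
(1-b)^2\Big(\frac q{2\beta^2\rho^2}-\frac1\beta\Big)\ge g(b)-o(1)\qquad(R\to\infty),
\]
uniformly in $\phi$. Choose $b$ close to $1$ and then $R$ large.
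\end{proof}

\subsection{The limiting boundary problem}
For $\xi\in\R^2$ let
\[
\cF_\xi(v)=\int_{\{y_3>\xi\cdot y'\}}\Big(|\Db^0v|^2-|v|^2+\frac12|v|^4\Big)dy .
\]
To a slope $\tau>0$ we associate
\begin{equation}\label{gamma}
\gamma=\frac{\tau^2}{2\sqrt2},
\end{equation}
and $o_\tau(1)$ denotes a quantity that tends to $0$ with $\tau$.

\begin{lem}\label{lem:trial}
Let $\tau=|\xi|>0$. There are $R$ and $v\in C_c^\infty(S_R\times\R)$ such that, for all $\tilde\xi$ near $\xi$,
\[
\cF_{\tilde\xi}(v)\le-\Big(\frac2{3\beta}-o_\tau(1)\Big)\gamma^3R^2 .
\]
\end{lem}

\begin{proof}
We compute in coordinates where $\xi=\tau e_1$, and put $s=y_3-\tau y_1$. Take $\phi$ from Lemma~\ref{lem:beta}(1) and let $\phi_1=D^0_-\phi$. Then $D_+^0\phi_1=-2\phi$, the functions $\phi,\phi_1,D_-^0\phi_1$ are orthogonal on a period cell, and $|\phi_1|^2$ has mean $2$. For real functions $f_0,f_1$, the quadratic part of the energy of $f_0(s)\phi(y')+f_1(s)\phi_1(y')$, per unit horizontal area, is therefore
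\[
\int_0^\infty\Big((1+\tau^2)(f_0'^2+2f_1'^2)+4f_1^2-2\tau(f_0f_1'-f_1f_0')\Big)ds .
\]
Choose
\[
f_0(s)=\sqrt{\frac2\beta}\,\frac\gamma{1+\gamma s},\qquad f_1(s)=-\frac\tau{2\sqrt2}f_0(0)e^{-\sqrt2s}.
\]
The last integral is then $\int f_0'^2-\gamma f_0(0)^2+O(\tau^8)$. The quartic part is at most $\frac12(\beta+\eta)\int f_0^4+O_\eta(\tau^9)$. We have
\[
\int_0^\infty f_0'^2=\frac\beta2\int_0^\infty f_0^4=\frac{2\gamma^3}{3\beta},\qquad\gamma f_0(0)^2=\frac{2\gamma^3}\beta .
\]
As $\eta$ is arbitrary, the energy per unit area can be made at most $-(\frac2{3\beta}-o_\tau(1))\gamma^3$.

Now cut off at a large value of $|s|$, which changes the energy per unit area as little as we wish. Then cut off in a unit layer along $\partial S_R$, at a cost $O(R)$, and take $R$ large. Finally, $\cF_{\tilde\xi}(v)$ is continuous in $\tilde\xi$.
\end{proof}

\section{The sharp $L^\infty$-bound}\label{sec:Linfty}

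\subsection{Higher Landau levels}

\begin{lem}\label{lem:w}
At every point with $d\ge4\ep$,
\begin{equation}\label{west}
\ep^{-1}|w|+|D_3^2u+\lambda u|\le C(\fh+\cM^2)\cM+C\ep^{-3}e^{-\sigma d/\ep}.
\end{equation}
\end{lem}

\begin{proof}
Apply $D_+$ to \eqref{equ} and use \eqref{comm}. This gives
\begin{equation}\label{eqw}
(-\Db^2+V)w=-D_+\big((h_3+|u|^2)u\big)+D_3(h_+u)+h_+D_3u ,
\end{equation}
where $V=\ep^{-2}+h_3-\lambda$ lies between $\frac12\ep^{-2}$ and $2\ep^{-2}$. The right side has the form $\Db\cdot X+X_0$, with
\[
|X|+\ep|X_0|\le C\Theta,\qquad\Theta:=(\fh+\cM^2)\cM .
\]
Fix $x$ and test \eqref{eqw} with $\zeta^2\bar w$, where $\zeta(y)=\min(1,d(y)/\ep)\,e^{-|x-y|/4\ep}$. We obtain
\[
\|\Db(\zeta w)\|_2^2+\frac{\|\zeta w\|_2^2}{2\ep^2}\le\|w\nabla\zeta\|_2^2+\|\zeta X\|_2\big(\|\Db(\zeta w)\|_2+\|w\nabla\zeta\|_2\big)+\|\zeta X_0\|_2\|\zeta w\|_2 .
\]
Here $|\nabla\zeta|^2\le\frac18\ep^{-2}\zeta^2+2\ep^{-2}e^{-|x-y|/2\ep}\mathbf 1_{d<\ep}$, and $|w|\le C\ep^{-2}$. Therefore
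\[
\ep^{-2}\|\zeta w\|_2^2\le C\int_\Omega e^{-|x-y|/2\ep}\big(\Theta(y)^2+\ep^{-6}\mathbf 1_{d(y)<\ep}\big)dy .
\]
Since $\Theta(y)^2\le e^{3\sigma|x-y|/\ep}\Theta(x)^2$ and $3\sigma<\frac12$, the root mean square of $\ep^{-1}w$ on $B(x,\ep)$ is bounded by the right side of \eqref{west}.

Rescale to unit size in the gauge of Lemma~\ref{lem:apriori}. Interior estimates for $\curl h=j$, $\Div h=0$, together with $\ep|j|\le C$, bound the $C^{1/2}$ norm of the rescaled $h$ by $C\fh(x)$. So the rescaled $X$ has $C^{1/2}$ norm at most $C\Theta(x)$. The Schauder estimate for equations in divergence form now bounds $\ep^{-1}|w(x)|+|\Db w(x)|$ by the right side of \eqref{west}. By \eqref{equ}, $D_3^2u+\lambda u=(h_3+|u|^2)u-D_-w$, and the lemma follows.
\end{proof}

\subsection{An estimate in a tube}

\begin{prop}\label{prop:tube}
Let $x_0\in\Omega$ and $0<r\le d(x_0)/2$. If $\lambda\le r^{-2}$ and $\fh\le r^{-2}$ on $B=B(x_0,r)$, then $|u(x_0)|\le C/r$.
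\end{prop}

\begin{proof}
We may assume $x_0=0$ and, since $|u|\le\kappa$, that $r\ge16\ep$. For $0<\delta\le\sigma/2$ set
\[
W=\omega\zeta^4,\qquad\omega=e^{-\delta|x'|/\ep},\qquad\zeta=[1-|x|/r]_+ .
\]
Testing \eqref{equ} with $W\bar u$ gives
\[
\int W\big(|D_3u|^2+|w|^2+|u|^4\big)=\int W(\lambda-h_3)|u|^2-\re\int\bar u\,(\partial_3W\,D_3u+\partial_-W\,w).
\]
We apply Young's inequality to the terms in which $\zeta$ is differentiated. Since $\omega$ does not depend on $x_3$, this leaves
\begin{equation}\label{tube1}
\int W\big(\tfrac12|D_3u|^2+|u|^4\big)\le\frac{10}{r^2}\int\omega\zeta^2|u|^2+\frac\delta\ep\int W|u||w| .
\end{equation}
The first term on the right is at most $\frac14\int W|u|^4+Cr^{-4}\int_B\omega$. For the second, Lemma~\ref{lem:w} gives $\ep^{-1}|u||w|\le C(\cM^4+r^{-4})$ on $B$. Moreover
\[
W(x)\le8e^{\delta|x-y|/\ep}W(y)+8\omega(x)|x-y|^4r^{-4}.
\]
Jensen's inequality and $\ep|u|\le C$ therefore imply
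\[
\int W\cM^4\le C\int W|u|^4+Cr^{-4}\int_B\omega ,
\]
with $C$ independent of $\delta$. We fix $\delta$ so small that the resulting quartic term is absorbed in \eqref{tube1}. Since $\int_B\omega\le C\ep^2r$, we get
\[
\int W\big(|D_3u|^2+|u|^4\big)\le C\ep^2r^{-3}.
\]
We have $W\ge c$ on the tube $\{|x'|\le4\ep,\ |x_3|\le r/4\}$. On each vertical segment of this tube, the inequality $|\partial_3|u||\le|D_3u|$ gives
\[
\sup|u|^2\le Cr\int\big(|D_3u|^2+|u|^4\big)dx_3+Cr^{-2}.
\]
Integrating in $x'$, we find $\ep^{-3}\int_{B(0,4\ep)}|u|^2\le Cr^{-2}$. Lemma~\ref{lem:apriori} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Linfty}]
Put $d_\ep=d+\ep$. Then $d_\ep(x)\le(1+|x-y|/\ep)\,d_\ep(y)$, so bounds on $u$ and $h$ in terms of $d_\ep$ pass to $\cM$ and $\fh$.

Since $\fh\le C\ep^{-1}$, Proposition~\ref{prop:tube} and $|u|\le\kappa$ give $\cM^2\le C([\lambda]_++\ep^{-1}+d_\ep^{-2})$. By \eqref{apriori},
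\[
|j|\le C\big(1+\ep[\lambda]_++\ep d_\ep^{-2}\big).
\]
The measure $\ep d_\ep^{-2}dy$ on $\Omega$ gives mass at most $Cs^2$ to any ball of radius $s$. Its contribution to \eqref{BS} from $B(x,d_\ep(x)/2)$ is bounded, and so is the contribution from each dyadic shell outside this ball. Hence $|h|\le C(1+\ep[\lambda]_++|\log d_\ep|)$. In particular
\begin{equation}\label{hbound}
\fh\le C\big(\ep[\lambda]_++d_\ep^{-1}\big).
\end{equation}
We apply Proposition~\ref{prop:tube} again, now with $r^{-2}=C([\lambda]_++d^{-2})$, and obtain
\begin{equation}\label{Mbound}
|u|+\cM\le C\big([\lambda]_+^{1/2}+d_\ep^{-1}\big).
\end{equation}
Dividing by $\kappa$ proves the theorem.
\end{proof}

\subsection{Consequences}
Let
\[
\Lambda(x)=|\lambda|^{1/2}+d_\ep(x)^{-1},\qquad\text{so that }\ c\le\Lambda\le C\ep^{-1}.
\]

\begin{corol}\label{cor:point}
On $\overline\Omega$ we have
\begin{equation}\label{point}
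|u|\le C\Lambda,\qquad|h|\le C\Lambda,\qquad|D_3u|\le C\Lambda^2,\qquad|w|\le C\ep\Lambda^3 .
\end{equation}
\end{corol}

\begin{proof}
The first two bounds follow from \eqref{Mbound} and \eqref{hbound}. Where $d\le8\ep$ the other two follow from \eqref{apriori}. Where $d\ge4\ep$, Lemma~\ref{lem:w} gives $\ep^{-1}|w|+|D_3^2u|\le C\Lambda^3$. At points with $d\ge8\ep$, we then bound $D_3u$ by interpolation on a vertical segment of length $c/\Lambda$, on which $A_3$ can be gauged away.
\end{proof}

\begin{lem}\label{lem:local}
For every $\eta>0$ there are $R$ and $\delta>0$ with the following property. If $\ep\Lambda(x)\le\delta$, then the means $\rho$ of $|u|^2$ and $q$ of $|u|^4$ over the horizontal square of side $R\ep$ centered at $x$ satisfy $q\ge\beta\rho^2-\eta\Lambda(x)^4$.
\end{lem}

\begin{proof}
Consider any sequence of critical points and points $x$ with $\ep\Lambda(x)\to0$. By Lemma~\ref{lem:apriori} and \eqref{point}, a subsequence of $u(x+\ep\,\cdot)/\Lambda(x)$ converges in $C^1_{\rm loc}(\R^3)$, in the gauges of that lemma. The limit $\phi$ satisfies $D^0_+\phi=0$ and $|\phi|\le C$. Take $R$ from Lemma~\ref{lem:beta}(2), with $\eta/2$ in place of $\eta$, and argue by contradiction.
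\end{proof}

For bounded $\lambda$, the induced field $h_3$ could a priori shift $\lambda$ in \eqref{equ} by an amount of order one. Minimality excludes this.

\begin{lem}\label{lem:h}
If $\lambda$ is bounded and $(\psi,\Ab)$ are minimizers, then $h\to0$ locally uniformly in $\Omega$.
\end{lem}

\begin{proof}
Let $X$ be a vector field with $\|X\|_{C^1(\R^3)}\le1$. Tile $\R^3$ by cubes of side $l=\ep^{1/3}$. Let $\zeta$ be the minimum of $1$ and of $\ep^{-1}$ times the distance to their faces. Since $\|\Db u\|_2\le\kappa\|u\|_2$, we can translate the tiling so that
\[
\int_{\{\zeta<1\}}\big(|u|^2+\ep^2|\Db u|^2\big)\le C\frac\ep l\|u\|_2^2 .
\]
Consider the competitor equal to $\zeta u\,e^{isX(z)\cdot x}$ on the cube with center $z$, where $s\in\R$. By \eqref{IMS} and minimality,
\[
0\le2s\kappa^2\int X\cdot j+C\Big(\frac1{\ep l}+\frac{|s|l}\ep+s^2\Big)\|u\|_2^2 .
\]
Take $s=\pm\ep^{-2/3}$. By \eqref{Mbound}, $\|u\|_2^2=O(\ep^{-1})$, so $\int X\cdot j=O(\ep^{1/3})$.

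For $x$ in a compact subset of $\Omega$, split the Biot--Savart kernel into a smooth part and a part supported in $B(x,d(x)/2)$. The first contributes $O(\ep^{1/3})$ to $h(x)$. The second contributes $O(\ep)$, because $|j|\le C\ep\cM^2=O(\ep)$ on that ball.
\end{proof}

\section{Upper bounds for the density}\label{sec:upper}

From now on we assume \eqref{regime}, so that $\ep\mu\to0$, and $(\psi,\Ab)$ is a minimizer.

\subsection{Averaged equations}
Multiply \eqref{equ} by $\bar u$ and by $2\overline{D_3u}$, take real parts, and use \eqref{comm}. This gives two identities:
\begin{gather}
\tfrac12\partial_3^2|u|^2+\re\partial_-(\bar uw)=|D_3u|^2+|w|^2+|u|^4-(\lambda-h_3)|u|^2,\label{id1}\\
\partial_3\big(|D_3u|^2-|w|^2+\lambda|u|^2-\tfrac12|u|^4\big)+2\re\partial_-(\overline{D_3u}\,w)=h_3\partial_3|u|^2+2\re(\overline{h_+u}\,w).\label{id2}
\end{gather}
The large horizontal derivatives of $u$ enter them only through $w$, which is small.

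Let $\varphi$ be smooth on a closed disc in $\R^2$, with $|\nabla\varphi|\le1$. Let $\chi\ge0$ be smooth and compactly supported in the interior of the disc, with $\int\chi=1$. Both are independent of $\kappa$. The \emph{slice} at height $t$ is the graph of $\varphi+t$. For slices contained in $\overline\Omega$, let $\Lambda(t)$ be the maximum of $\Lambda$ on the slice, and put
\[
\av f(t)=\int\chi(x')f(x',\varphi(x')+t)\,dx' .
\]
Denoting $t$-derivatives by primes, we have
\begin{equation}\label{rule}
\av{\partial_3f}=\av f',\qquad\av{\partial_kf}=-\av{f\partial_k\varphi}'-\int f(x',\varphi(x')+t)\,\partial_k\chi\,dx'\quad(k=1,2).
\end{equation}
Define
\begin{gather*}
m=\av{|u|^2},\qquad K=\av{|D_3u|^2},\qquad G=\av{|w|^2},\qquad Q=\av{|u|^4},\qquad J=\re\av{\bar uw\,\partial_-\varphi},\\
P=m'-2J,\qquad E=K-G+\lambda m-\tfrac12Q-2\re\av{\overline{D_3u}\,w\,\partial_-\varphi}.
\end{gather*}
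We write $O_\chi$ and $C_\chi$ when the constant may depend on $\chi$. The Cauchy--Schwarz inequality and \eqref{point} give
\begin{equation}\label{basic}
m'^2\le4mK,\qquad m^2\le Q,\qquad|J|\le C\ep\Lambda^4,\qquad G\le C\ep^2\Lambda^6 .
\end{equation}
Averaging \eqref{id1} and \eqref{id2} gives
\begin{align}
P'&=2(K+G+Q-\lambda m)+2\av{h_3|u|^2}+O_\chi(\ep\Lambda^4),\label{Pprime}\\
E'&=O_\chi(\Lambda^4).\label{Eprime}
\end{align}

Finally, for every $\eta>0$ there is $\delta>0$, independent of $\varphi$ and $\chi$, such that for large $\kappa$
\begin{equation}\label{Qbeta}
Q(t)\ge\beta m(t)^2-\eta\Lambda(t)^4\qquad\text{whenever }\ep\Lambda(t)\le\delta .
\end{equation}
Indeed, above a square of side $R\ep$, the values of $|u|$ on the slice differ by $O(R\ep\Lambda^2)$ from those on a horizontal square. So Lemma~\ref{lem:local} also holds on slices. Integrate it against $\chi$ with respect to the center of the square and use Jensen's inequality. This gives \eqref{Qbeta}, because the means of $\chi$ over squares of side $R\ep$ converge to $\chi$ in $L^1$.

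\begin{lem}\label{lem:sub}
Let $\varrho=\varrho(\kappa)\gg\ep$ satisfy $\varrho^2\lambda\to\lambda_0\in\R$. Suppose that on the slices $t=\varrho s$, locally uniformly for $s$ in an open interval, $\varrho\Lambda$ is bounded and $\varrho^2h\to0$. Then a subsequence of $\varrho\sqrt{\beta m(\varrho s)}$ converges locally uniformly to a function $f$. On the set where it is positive, $f$ is locally $W^{2,\infty}$ and satisfies $f''\ge f^3-\lambda_0f$.
\end{lem}

\begin{proof}
By \eqref{point}, along a subsequence $\varrho^2m(\varrho\,\cdot)\to m_0$ locally uniformly, while $\varrho^4K(\varrho\,\cdot)$ and $\varrho^4Q(\varrho\,\cdot)$ have local weak-$*$ limits $K_0$ and $Q_0$. Passing to the limit in \eqref{basic}, \eqref{Pprime} and \eqref{Qbeta} gives
\[
\tfrac12m_0''=K_0+Q_0-\lambda_0m_0,\qquad m_0'^2\le4m_0K_0,\qquad Q_0\ge\beta m_0^2 .
\]
Now substitute $m_0=f^2/\beta$.
\end{proof}

\subsection{The critical window}\label{sec:window}
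A positive solution of \eqref{large} is symmetric about its minimum point. Its minimum value $a$ satisfies $a^2>[\lambda_0]_+$, and $2F'^2=(F^2-a^2)(F^2+a^2-2\lambda_0)$. Its interval of existence therefore has length
\[
2\sqrt2\int_1^\infty\frac{ds}{\sqrt{(s^2-1)(a^2(s^2+1)-2\lambda_0)}} .
\]
This length decreases continuously and strictly from $\infty$ to $0$ as $a$ increases. Hence \eqref{large} has a unique positive solution on each bounded interval, and the solution depends continuously on the interval.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Local boundedness follows from \eqref{Mbound}. Pass to a subsequence along which $|u|^2\rightharpoonup\rho$. Let $Z\subset\Omega$ be the product of a closed disc and a compact interval $I$, and let $F$ solve \eqref{large} on $I$. By Lemma~\ref{lem:h}, we may apply Lemma~\ref{lem:sub} in a neighborhood of $I$, with $\varphi=0$, $\varrho=1$ and any $\chi$ supported in the disc.

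The quotient $f/F$ tends to $0$ at the ends of $I$. Wherever it exceeds $1$,
\[
\big(F^2(f/F)'\big)'=f''F-fF''\ge fF(f^2-F^2)>0 ,
\]
so it has no maximum larger than $1$. Thus $f\le F$. As $\chi$ is arbitrary, $\beta\rho\le F^2$ almost everywhere in $Z$. Use the countably many cylinders $Z$ with rational data, and let $I$ increase to the chord.
\end{proof}

\subsection{Decay along the field lines}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Here $\lambda=-\mu^2$, and constants may depend on $U$ and $s$. Choose $r>0$ so that, for every $x_0\in\overline U$, we have $d\ge2r$ on the cylinder
\[
Z=\{|x'-x_0'|<r,\ |x_3-x_{0,3}|<s\}.
\]
Fix $x_0$ and translate it to $0$. By \eqref{hbound} and \eqref{Mbound}, $|u|$, $\cM$ and $\fh$ are bounded on $\Omega'=\{x\in\Omega:d\ge r\}$. With $\mu_1=\mu-1$, put
\[
b(x)=\exp\big(\mu_1s(|x'|/r-1)\big)\cosh(\mu_1x_3),\qquad S=\max_{\Omega'}|u|/b .
\]
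We claim that $S\le C$. Outside $Z$ we have $b\ge\frac12$, so we may assume that $S>0$ is attained in $Z$.

The function $\log b$ is $C\mu$-Lipschitz, $b\ge e^{-\mu s}$, and $\ep\mu\to0$. Hence $\cM\le C(S+1)b$ on $Z$. By Lemma~\ref{lem:w}, $|D_3^2u-\mu^2u|\le C(S+1)b$ on $Z$. At the maximum point,
\[
\mu_1^2Sb\ge\partial_3^2|u|\ge\re(\bar uD_3^2u)/|u|\ge\mu^2Sb-C(S+1)b .
\]
Since $\mu^2-\mu_1^2\to\infty$, the claim follows. It gives $|u(0)|\le Ce^{-\mu s}$.
\end{proof}

\section{Lower bounds for the density}\label{sec:lower}

Let $p\in\partial\Omega$ have a small slope $\tau=\tau(p)>0$, and define $\gamma$ by \eqref{gamma}. The reflection $(x_3,A_3)\mapsto(-x_3,-A_3)$ preserves the form of \eqref{GL}. We may therefore assume that near $p$
\[
\Omega=\{t>0\},\qquad t=x_3-\varphi(x').
\]
Choose $r_0,t_*\in(0,1)$ so small that, for $|x'-p'|\le r_0$:
\begin{itemize}
\item $|\nabla\varphi(x')|\le\tau_1:=\tau(1+\tau)$;
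\item Lemma~\ref{lem:trial} for $\xi=\nabla\varphi(p')$ applies to $\tilde\xi=\nabla\varphi(x')$;
\item $t/2\le d\le t$ when $0\le t\le t_*$.
\end{itemize}
We use slices over this disc, with an arbitrary weight $\chi$. Then
\begin{equation}\label{Lt}
\Lambda(t)\le\frac C{t+\ep}\qquad\text{for }0\le t\le t_1:=t_*/\mu .
\end{equation}
In the next two subsections, $C$ is independent of $p$ and $\chi$.

\subsection{The boundary layer}

\begin{prop}\label{prop:seed}
Let $\hat m(s)$ be a locally uniform limit of $\ep^2m(\ep s)$ along a subsequence. Then, uniformly in $p$, $\chi$ and the subsequence,
\[
\sup_{z\ge0}\Big|\frac1\gamma\sqrt{\hat m(z/\gamma)}-\sqrt{\frac2\beta}\,\frac1{1+z}\Big|=o_\tau(1).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the limiting relations.} We introduce
\[
G_-=\av{|D_-u|^2},\qquad Y=J+\tfrac12\av{|\nabla\varphi|^2|u|^2}' .
\]
Regard all averages as functions of $s=t/\ep$. Multiply $m$ by $\ep^2$, multiply $P$ and $Y$ by $\ep^3$, and multiply $K,G,G_-,Q$ by $\ep^4$. By Lemma~\ref{lem:apriori}, these functions converge locally uniformly on $[0,\infty)$ along a subsequence. In this proof we denote the limits by the same letters, so $m=\hat m$. By \eqref{point} and \eqref{Lt},
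\[
m\le C(1+s)^{-2},\qquad|P|+|Y|\le C(1+s)^{-3},\qquad K+G+Q\le C(1+s)^{-4}.
\]
In the computations below, the terms containing $\lambda$, $h$, derivatives of $\chi$ or higher derivatives of $\varphi$ tend to zero as distributions in $s$.

By \eqref{Pprime}, $P'=2(K+G+Q)$. The boundary condition gives $\partial_3|u|^2=\nabla\varphi\cdot\nabla_{x'}|u|^2$ at $t=0$. Averaging with \eqref{rule}, we see that $m'$ and $-\av{|\nabla\varphi|^2|u|^2}'$ have the same rescaled limit there. This says that $P(0)=-2Y(0)$. Hence
\begin{equation}\label{Y0}
Y(0)=I:=\int_0^\infty(K+G+Q)\,ds .
\end{equation}

Next, \eqref{comm} gives the identities
\begin{gather*}
\partial_3(\bar uw)-\partial_+(\bar uD_3u)=\overline{D_3u}\,w-\overline{D_-u}\,D_3u-h_+|u|^2,\\
\Delta_{x'}|u|^2-2\re\partial_-(\bar uw)=|D_-u|^2-|w|^2-2(\ep^{-2}+h_3)|u|^2 .
\end{gather*}
Multiply the first by $\partial_-\varphi$ and take real parts. Averaging both and passing to the limit, we get
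\[
|Y'|\le\tau_1\sqrt K\big(\sqrt G+\sqrt{G_-}\big),\qquad2Y'=G_--G-2m .
\]
Together these imply $(\sqrt{G_-}-\tau_1\sqrt K)^2\le2m+(\sqrt G+\tau_1\sqrt K)^2$. Put $M=\sup m$. Using also the definition of $Y$, we obtain
\begin{equation}\label{Ybounds}
|Y|\le\tau_1\sqrt M\big(\sqrt G+\tau_1\sqrt K\big),\qquad|Y'|\le\tau_1\sqrt{2MK}+C\tau(K+G).
\end{equation}

\emph{Step 2: the energy that the boundary can supply.} Since $\sqrt2\tau^2=4\gamma$, \eqref{Ybounds} gives
\[
|(Y^2)'|\le\big(4\gamma M(1+C\tau)+C\tau\|Y\|_\infty\big)(K+G).
\]
Integrate, and use $Y(\infty)=0$ and $I\le\|Y\|_\infty$. For small $\tau$ we find
\begin{equation}\label{Ibound}
I\le\|Y\|_\infty\le C\gamma M,\qquad|(Y^2)'|\le4\gamma M(1+C\tau)(K+G).
\end{equation}
Choose $L\in[0,1/\tau]$ with $(K+G)(L)\le\tau I$. By \eqref{Ybounds} and \eqref{Ibound}, $|Y(L)|\le C\sqrt\tau\,\gamma M$. With $I_L=\int_0^L(K+G)$, we deduce
\[
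Y(0)\le|Y(L)|+2\sqrt{(1+C\tau)\gamma MI_L}\le I_L+(1+C\sqrt\tau)\gamma M .
\]
By \eqref{Y0}, this gives
\begin{equation}\label{supply}
\int_L^\infty K+\int_0^\infty Q\le(1+C\sqrt\tau)\gamma M .
\end{equation}

\emph{Step 3: minimality.} We claim that
\begin{equation}\label{demand}
\frac12\int_0^\infty Q\ge e_\tau:=\Big(\frac2{3\beta}-o_\tau(1)\Big)\gamma^3 .
\end{equation}
Take $R$ and $v$ from Lemma~\ref{lem:trial}. For a boundary point $q=(q',\varphi(q'))$, put $v_q=\ep^{-1}v((x-q)/\ep)$ in the gauge of Lemma~\ref{lem:apriori} at $q$. Then $\ep\cF(v_q)\to\cF_{\nabla\varphi(q')}(v)\le-e_\tau R^2$, uniformly in $q$.

Let $O=\{\chi>a\}$ with $a>0$, and let $O'\Subset O$ be open. Apply \eqref{compare} with
\[
\zeta=1-\zeta_1(x')\zeta_2(t/S\ep)
\]
near $p$, and $\zeta=1$ elsewhere. Here $\zeta_1\in C_c^\infty(O;[0,1])$ equals $1$ near $\overline{O'}$,\ $\zeta_2(s)=\min(1,[2-s]_+)$, and $S$ is large. As trial function, take the sum of the $v_q$ over the centers $q'$ of those squares in a grid of side $R\ep$ that meet $O'$. By \eqref{Lt},
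\[
\int|\nabla\zeta|^2|u|^2\le C|O|(S\ep)^{-3}+o(\ep^{-3}).
\]
Letting $\kappa\to\infty$ and then $O'\uparrow O$, we get
\[
\liminf_{\kappa\to\infty}\frac{\ep^3}2\int_{\{x'\in O,\ 0<t<2S\ep\}}|u|^4\ge(e_\tau-CS^{-3})|O| .
\]
Integrate in $a$, using Fatou's lemma, and let $S\to\infty$. This proves \eqref{demand}.

\emph{Step 4: the profile.} Let $\Phi(z)=\gamma^{-1}\sqrt{m(z/\gamma)}$. By \eqref{basic} and \eqref{Ibound},
\[
\tfrac23\|\Phi\|_\infty^3\le\int_0^\infty(\Phi'^2+\Phi^4)\le\gamma^{-3}I\le C\|\Phi\|_\infty^2 .
\]
Also $\Phi(z)\le C/z$. Hence, from any sequence of data with $\tau\to0$, we can extract a subsequence along which $\Phi\to\Phi_0$ uniformly and $\Phi'\rightharpoonup\Phi_0'$ in $L^2$. By \eqref{Qbeta}, $\gamma^{-4}Q(z/\gamma)\ge\beta\Phi(z)^4-o_\tau(1)$, locally uniformly for $z>0$.

Subtract \eqref{demand} from \eqref{supply} and divide by $\gamma^3$. Since $\gamma L\to0$, we obtain
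\begin{equation}\label{limit1d}
\int_0^\infty\Big(\Phi_0'^2+\frac\beta2\Phi_0^4\Big)-\alpha^2\le-\frac2{3\beta},\qquad\alpha:=\max\Phi_0 .
\end{equation}
If $\Phi_0(z_0)=\alpha$, the left side equals
\[
\int_0^{z_0}\Big(\Phi_0'^2+\frac\beta2\Phi_0^4\Big)+\int_{z_0}^\infty\Big(\Phi_0'+\sqrt{\frac\beta2}\,\Phi_0^2\Big)^2+\Big(\frac{\sqrt{2\beta}}3\alpha^3-\alpha^2\Big).
\]
The last bracket is at least $-2/(3\beta)$, with equality only for $\alpha=\sqrt{2/\beta}$. So \eqref{limit1d} forces $\alpha=\sqrt{2/\beta}$,\ $z_0=0$ and $\Phi_0'=-\sqrt{\beta/2}\,\Phi_0^2$. Thus $\Phi_0(z)=\sqrt{2/\beta}/(1+z)$, whatever the sequence.
\end{proof}

\subsection{A monotonicity formula}\label{sec:mono}
We return to the unscaled averages. The next lemma carries a lower bound across all the scales between $\ep$ and $1/\mu$.

\begin{lem}\label{lem:mono}
For $\ep\le t_0\le t\le t_1$,
\[
(t^3m)'(t)\ge(t^3m)'(t_0)-C\frac\ep{t_0}-C_\chi\frac t{t_1}.
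\]
\end{lem}

\begin{proof}
We have $|E(t_1)|\le Ct_1^{-4}$, so \eqref{Eprime} and \eqref{Lt} give $E(t)=O_\chi(t^{-3}t_1^{-1})$. The same bound holds for $\lambda m$, for $\av{h_3|u|^2}$ and for $\ep\Lambda^4$. The definition of $E$ and \eqref{point} now give
\[
Q=2K+O(\ep t^{-5})+O_\chi(t^{-3}t_1^{-1}).
\]
Inserting this in \eqref{Pprime} eliminates the nonlinearity:
\[
P'=6K+O(\ep t^{-5})+O_\chi(t^{-3}t_1^{-1}).
\]
Let $\mathcal N=t^3P+3t^2m$. Since $P=m'+O(\ep t^{-4})$, we have $\mathcal N=(t^3m)'+O(\ep/t)$, and
\[
\mathcal N'=6t\,(t^2K+tm'+m)+O(\ep t^{-2})+O_\chi(t_1^{-1}).
\]
The bracket equals $\av{|tD_3u+u|^2}\ge0$. It remains to integrate from $t_0$ to $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $r\le r_0$, and let $\eta$ be small. Choose $\chi$ within distance $\eta$ in $L^1$ of the normalized characteristic function of $\{|x'-p'|<r\}$. We have $t^2|u|^2\le C$ for $t\le t_1$, and $4E_2=2/\beta$. It is therefore enough to prove that $|t^2m-2/\beta|\le C\eta$ in the stated range.

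For the lower bound, choose $z_1\ge1$ so large that the derivative of $\frac2\beta z^3(1+z)^{-2}$ exceeds $2/\beta-\eta/2$ on $[z_1,2z_1]$. Apply Proposition~\ref{prop:seed} at $z_1$ and $2z_1$, and then the mean value theorem. If $\tau<\tau_0(\eta,\Omega)$, then for all large $\kappa$ there is
\[
t_0\in[z_1\ep/\gamma,\,2z_1\ep/\gamma]\qquad\text{with}\qquad(t^3m)'(t_0)\ge2/\beta-\eta .
\]
Since $\ep/t_0\le\gamma$, after decreasing $\tau_0$ we obtain from Lemma~\ref{lem:mono}
\[
(t^3m)'\ge2/\beta-3\eta\qquad\text{on }[t_0,\ \eta t_1/C_\chi].
\]
On this interval $t^2m\ge(2/\beta-3\eta)(1-t_0/t)$. This gives the lower bound if $N$ is large.

If the upper bound failed for every $N$, there would be a sequence of heights $\varrho$ with $\varrho/\ep\to\infty$, $\mu\varrho\to0$ and $\varrho^2m(\varrho)\ge2/\beta+\eta$. By \eqref{point} and \eqref{Lt}, Lemma~\ref{lem:sub} applies on $(0,\infty)$ with $\lambda_0=0$. It gives a function with $f(s)\le C/s$,\ $f(1)^2>2$, and $f''\ge f^3$ where $f>0$. For $0<a<1$, the function $\sqrt2/(s-a)$ solves $F''=F^3$. So $f-\sqrt2/(s-a)$ has no positive maximum on $(a,\infty)$, and is therefore nonpositive. Letting $a\to0$ gives $f(1)^2\le2$, a contradiction.
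\end{proof}

\subsection{Continuation along the chord}

\begin{lem}\label{lem:carleman}
For $a>0$ and $v\in C_c^2((0,\infty);\C)$,
\[
\frac{a^4}{16}\int t^{a-1}e^{2\mu t}|v|^2dt\le\int t^{a+3}e^{2\mu t}|v''+\lambda v|^2dt .
\]
\end{lem}

\begin{proof}
If $k\in\C$ and $|k|\le\mu$, an integration by parts gives
\[
-2\re\int t^ae^{2\mu t}\bar v(v'+kv)\ge a\int t^{a-1}e^{2\mu t}|v|^2 .
\]
By the Cauchy--Schwarz inequality,
\[
\frac{a^2}4\int t^{a-1}e^{2\mu t}|v|^2\le\int t^{a+1}e^{2\mu t}|v'+kv|^2 .
\]
Take $k^2=-\lambda$, and apply this a second time with $(v,k,a)$ replaced by $(v'+kv,-k,a+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\tau_*=\tau_0(E_2,\Omega)$ and $T=|x-p|$. Choose $r<T/4$ so small that Theorem~\ref{thm:tail} applies and that the column
\[
Z=\{|y'-p'|<3r,\ 0<t(y)<T\}
\]
satisfies $Z\subset\Omega$,\ $d\ge ct$ on $Z$, and $Z\cap\{t>T-3r\}\subset U$. In this proof, constants may depend on $Z$ and on the upper bound for $\lambda$. They do not depend on the exponent $a\ge3$, chosen below, unless this is indicated.

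Take $t_0=1/(2N\mu)$, with $N$ as in Theorem~\ref{thm:tail} and so large that $2t_0<T-3r$. Define
\begin{align*}
Z_0&=\{|y'-p'|<2r,\ t_0/2<t<T-2r\},\\
Z_1&=\{|y'-p'|<2r,\ t_0/4<t<T-r\},\\
Z_2&=\{|y'-p'|<3r,\ t_0/8<t<T-r/2\},
\end{align*}
and the weight
\[
W=t^{a-1}\exp\Big(2\mu t-\sqrt{\mu/\ep}\,\big[|y'-p'|-r\big]_+\Big).
\]
Theorem~\ref{thm:tail}, used for $t_0\le t\le2t_0$, gives
\begin{equation}\label{seedW}
\int_{Z_0}W|u|^2\ge c\,t_0^{a-2}.
\end{equation}

Let $\zeta(t)$ be a smooth cut-off that rises from $0$ to $1$ on $[t_0/4,t_0/2]$ and falls back to $0$ on $[T-2r,T-r]$. On each vertical line, gauge away $A_3$ and apply Lemma~\ref{lem:carleman} to $\zeta u$. Integrating in $y'$ gives
\begin{equation}\label{carl}
\frac{a^4}{16}\int_{Z_0}W|u|^2\le\int_{Z_1}Wt^4\big|\zeta(D_3^2u+\lambda u)+2\zeta'D_3u+\zeta''u\big|^2 .
\end{equation}
We claim that the right side is at most
\begin{equation}\label{claim}
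C\int_{Z_0}W|u|^2+C(t_0/2)^{a-2}+C_a\mu^4e^{2\mu T-\mu r}\int_U|u|^2+o(t_0^{a-2})
\end{equation}
as $\kappa\to\infty$ with $a$ fixed. Since $\ep\mu\to0$, the quantities $\ep^{a-2}$,\ $\mu^4e^{2\mu T-c/\ep}$ and $e^{2\mu T-r\sqrt{\mu/\ep}}$ are all $o(t_0^{a-2})$.

As $\lambda$ is bounded above, \eqref{hbound} and \eqref{Mbound} give $|u|+\cM+\fh\le C/t$ on $Z$. By Lemma~\ref{lem:w},
\begin{equation}\label{rem}
|D_3^2u+\lambda u|\le Ct^{-2}\cM+C\ep^{-3}e^{-ct/\ep}\qquad\text{on }Z_1 .
\end{equation}
So the first term on the right of \eqref{carl} contributes at most $C\int_{Z_1}W\cM^2+C_a\ep^{a-2}$. On $Z_2$ the Lipschitz constant of $\log W$ is $o(\ep^{-1})$. A point of $Z_1$ lies at distance at least $ct$ from the complement of $Z_2$. Hence, for large $\kappa$,
\[
\int_{Z_1}W\cM^2\le C\int_{Z_2}W|u|^2+C_a\ep^{a-2}.
\]
The bottom, top and lateral parts of $Z_2\setminus Z_0$ contribute at most the second, third and fourth terms of \eqref{claim}, respectively.

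It remains to treat the derivatives of $\zeta$. For $t\le t_0/2$, \eqref{point} gives $|2\zeta'D_3u+\zeta''u|\le Ct^{-3}$, which contributes at most $C(t_0/2)^{a-2}$. On $Z_3=Z_1\cap\{t>T-2r\}$, interpolation on vertical segments and \eqref{rem} give
\[
\int_{Z_3}|D_3u|^2\le C\int_{Z_3}\big(|u|^2+|D_3^2u|^2\big)\le C\mu^4\Big(\int_U|u|^2+e^{-c/\ep}\Big).
\]
This proves \eqref{claim}.

By \eqref{seedW}, we can fix $a$ so large that the first two terms of \eqref{claim} are absorbed in the left side of \eqref{carl}. For large $\kappa$ we conclude that
\[
\int_U|u|^2\ge c\,\mu^{-a-2}e^{\mu r}e^{-2\mu T}\ge c\,e^{-2\mu T}.
\]
Since $\mu\le C+\sqrt{[-\lambda]_+}$, the theorem follows.
\end{proof}

\section{Proof of the Abrikosov asymptotics}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Here $\lambda\to\infty$ and $\ep^2\lambda\to0$. On compact subsets of $\Omega$ we have $\Lambda=O(\sqrt\lambda)$. Along a subsequence,
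\[
\lambda^{-1}|u|^2\rightharpoonup\rho,\qquad\lambda^{-2}|u|^4\rightharpoonup q,\qquad\lambda^{-2}|D_3u|^2\rightharpoonup k
\]
weakly-$*$ in $L^\infty_{\rm loc}(\Omega)$. Divide \eqref{id1} by $\lambda^2$ and use \eqref{point}. In the limit,
\[
k+q=\rho .
\]
Taking means over squares of side $R\ep$ does not change these weak limits. So Lemma~\ref{lem:local} and convexity give $q\ge\beta\rho^2$. It follows that
\begin{equation}\label{half}
q\le\rho\le1/\beta .
\end{equation}

We now show that $q\ge1/\beta$. Let $B'\Subset B\Subset\Omega$ be balls, and take $\phi$ from Lemma~\ref{lem:beta}(1). Fix a large $R$. Up to a volume $o(1)$, fill $B'$ with disjoint cubes of side $R\lambda^{-1/2}$. We have $|h|=O(\sqrt\lambda)$ on $B$. By the Poincar\'e lemma, each cube therefore has a gauge in which $\kappa H\Ab=\ep^{-2}\Ab_0+O(R)$.

In this gauge put $v=\sqrt{\lambda/\beta}\,\xi(x)\phi(x'/\ep)$, where $\xi$ is the minimum of $1$ and of $\sqrt\lambda$ times the distance to the boundary of the cube. By \eqref{comm},
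\[
\cF(v)=\int\Big(|D_+v|^2+|D_3v|^2+(h_3-\lambda)|v|^2+\frac12|v|^4\Big).
\]
We have $D_+^0\phi=0$, and the period of $|\phi(\cdot/\ep)|$ is $o(\lambda^{-1/2})$. Hence the energy of $v$ per unit volume is at most
\[
\lambda^2\Big(-\frac1\beta+\frac{\beta+\eta}{2\beta^2}+\frac CR+o(1)\Big).
\]
Apply \eqref{compare} to the sum of these functions, with a fixed $\zeta:\Omega\to[0,1]$ that vanishes on $B'$ and equals $1$ outside $B$. The term $\int|\nabla\zeta|^2|u|^2$ is $O(\lambda)$. Divide by $\lambda^2$, and let $\kappa\to\infty$, then $R\to\infty$ and $\eta\to0$. We get $\int_Bq\ge|B'|/\beta$.

As the balls are arbitrary, $q\ge1/\beta$. With \eqref{half} this gives $\rho=q=1/\beta=2E_2$. The limit does not depend on the subsequence. Since $u=\kappa\psi$ and $\lambda=\kappa^2(1-H/\kappa)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:main}, $\kappa^2\int_U|\psi|^2$ tends to $\infty$ if $\lambda\to+\infty$, and to $0$ if $\lambda\to-\infty$. If $\lambda$ is bounded, it is bounded above by Theorem~\ref{thm:Linfty} and away from zero by Theorem~\ref{thm:lower}. Every sequence has a subsequence of one of these three types, which gives the converse implications.
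\end{proof}

\end{document}
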